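\documentclass[a4paper,11pt]{article}
\usepackage{fullpage,lmodern,enumerate}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\mcA}{\mathcal A}
\newcommand{\mcB}{\mathcal B}
\newcommand{\mcN}{\mathcal N}
\newcommand{\mcQ}{\mathcal Q}
\newcommand{\mcW}{\mathcal W}
\newcommand{\RS}{\mathrm{RS}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\ceil}[1]{\lceil #1\rceil}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Perf}{Perf}

\newtheorem{thm}{Theorem}[section]
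\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rmk}{Remark}

\title{Contact rigidity of Brieskorn manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, in dimension at least five, the contact structure of a Brieskorn manifold usually determines its exponents. This holds whenever the singularity is terminal, for all Brieskorn spheres with $\sum 1/a_j<1$, and for a set of exponents of density one. Without any hypothesis, it determines them up to finitely many possibilities.

We also classify the links of all weighted homogeneous isolated compound Du Val singularities up to contactomorphism. The invariant behind these results is the behavior of $S^1$-equivariant symplectic homology at large primes.
\end{abstract}

\section{Introduction}

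For a tuple $a=(a_0,\ldots,a_n)$ of integers $a_j\geq2$, the Brieskorn manifold
\[
 \Sigma(a)=\{z\in\CC^{n+1}\mid z_0^{a_0}+\cdots+z_n^{a_n}=0,\ \|z\|=1\}
\]
carries a canonical contact structure. Many tuples give the same smooth manifold, and one would like to know which of them give the same contact manifold. We assume $n\geq3$ throughout, and we call $a$ \emph{rigid} if $\Sigma(b)$ is contactomorphic to $\Sigma(a)$ only when $b$ is a permutation of $a$.

Earlier results separate the members of particular families. Ustilovsky \cite{Ustil} did this for the spheres $\Sigma(p,2,\ldots,2)$, and more examples are in \cite{KvK,BMvK}. Uebele \cite{Uebele} proved that the manifolds $\Sigma(2\ell,2,2,2)$ are pairwise non-contactomorphic, although they have the same contact homology. Evans and Lekili \cite{EL} extended this to six families of compound Du Val (cDV) singularities, one of them subject to a mirror symmetry conjecture. Adaloglou, Pasquotto and Zanardini \cite{APZ} then classified the links of the invertible polynomials of type $cA_k$, which include all $\Sigma(2,2,p,q)$. For a recent family of links that are not index-positive, see \cite{GS}. Our main result holds in every dimension $\geq5$ and compares $\Sigma(a)$ with all other Brieskorn manifolds.

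\begin{thm}\label{thm_main}
The tuple $a$ is rigid in each of the following cases:
\begin{enumerate}[(i)]
 \item $\sum_j\ceil{L/a_j}\geq L+2$ for all integers $L\geq1$;
 \item $\sum_j1/a_j<1$, and no exponent divides the least common multiple of the others;
 \item $\sum_j1/a_j<1$, and $\Sigma(a)$ is a homotopy sphere.
\end{enumerate}
For arbitrary $a$, only finitely many tuples $b$ have $\Sigma(b)$ contactomorphic to $\Sigma(a)$.
\end{thm}

Condition (i) says that the singularity is terminal. It holds if two exponents equal $2$, so it covers the families of Ustilovsky and Uebele just mentioned. It also holds if $\sum 1/a_j>1+1/n$, as one sees by treating $L<n$ and $L\geq n$ separately. Condition (ii) holds for a proportion of the tuples in $[2,X]^{n+1}$ that tends to one, because an integer $\leq X^n$ has $X^{o(1)}$ divisors.

Case (i) comes from a statement about all weighted homogeneous polynomials. We normalize the degree to be $1$ and the weights to lie in $(0,\frac12]$, which is no restriction by \cite{Saito}.

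\begin{thm}\label{thm_wh}
Let $f,g\in\CC[z_0,\ldots,z_n]$ be weighted homogeneous with isolated singularities, and let $f$ be terminal.
\begin{enumerate}[(a)]
 \item If the links are contactomorphic, then $f$ and $g$ have the same sum of weights and the same characteristic polynomial of the monodromy. In particular, their Milnor numbers agree.
 \item For $n=3$, the links are contactomorphic if and only if $f$ and $g$ have the same weights.
\end{enumerate}
\end{thm}

For $n=3$, the terminal hypersurface singularities are the isolated cDV singularities \cite{Reid}. So (b) extends the classification of \cite{APZ} to the types $cD$ and $cE$, and it makes that of \cite{EL} unconditional. We do not prove that every tuple is rigid; the remaining cases are described in Section~\ref{sec_further}.

The starting point is the familiar fact that a $p$-fold covered orbit contributes the homology of the group $\ZZ/p$ to equivariant symplectic homology, see e.g.\ \cite{Zhao}. For a large prime $p$, these contributions begin in degrees that lie far apart. If the indices decrease with the period, we can isolate them and read off the periods of the Reeb flow. In the terminal case the indices increase, and the contributions may cancel. There we use a second filtration, which comes from the vanishing cycles and runs in the opposite direction.

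Section~\ref{sec_links} collects the facts we need about links. Section~\ref{sec_torsion} defines the invariant. The terminal case is treated in Section~\ref{sec_terminal}, and the rest of Theorem~\ref{thm_main} in Section~\ref{sec_negative}.

\section{Brieskorn manifolds and weighted homogeneous links}\label{sec_links}

\subsection{Basic definitions}

A reference for this subsection is \cite{KvK}. Let $f$ have weights $q_0,\ldots,q_n$ and an isolated singularity; in the Brieskorn case, $q_j=1/a_j$. Put
\[
 \rho=q_0+\cdots+q_n-1.
\]
The link $\Sigma_f$ is simply connected, and the Milnor fiber $W_f$ is a Weinstein filling with $c_1=0$. Complex conjugation $\Sigma_f\to\Sigma_{\bar f}$ reverses the coorientation, so we may assume that contactomorphisms preserve it.

There is a Morse--Bott contact form on $\Sigma_f$ with Reeb flow $z_j\mapsto e^{2\pi iq_jt}z_j$. The $T$-periodic points form the manifold
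\[
 \mcN_T=\Sigma_f\cap\CC^{I_T},\qquad I_T=\{j\mid Tq_j\in\ZZ\}.
\]
For $T\in\ZZ$, this is the link of $f|_{\CC^{I_T}}$, and we set $r_T=|I_T|-1$. For $T\notin\ZZ$, it is the unit sphere of $\CC^{I_T}$, and we set $r_T=|I_T|$. Thus $\mcN_T$ is non-empty exactly if $r_T\geq1$, and then it has dimension $2r_T-1$. Its Robbin--Salamon index is
\begin{equation}\label{eq_RS}
 \mu_\RS(T)=\sum_j\big(\floor{Tq_j}+\ceil{Tq_j}\big)-\floor T-\ceil T=2\rho T+O(1).
\end{equation}
We use \eqref{eq_RS} as a definition for all $T>0$, and write $s_T=\mu_\RS(T)-r_T+1$. On a Brieskorn manifold, all periods are integers $L$, and
\begin{equation}\label{eq_shift}
 s_L=2\Big(\sum_j\ceil{L/a_j}-L\Big)-n+1.
\end{equation}

\subsection{Topology}

If $r_T\geq1$, the rational homology of $\mcN_T/S^1$ is that of $\CC P^{r_T-1}$, together with some number $\kappa_T$ of further classes in degree $r_T-1$. The total Betti numbers are
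\begin{equation}\label{eq_betti}
 b(\mcN_T/S^1)=r_T+\kappa_T,\qquad b(\mcN_T)=2+2\kappa_T.
\end{equation}
For instance, $\Sigma(a_i,a_j)$ consists of $\gcd(a_i,a_j)$ circles, so it has $\kappa=\gcd(a_i,a_j)-1$.

Let $h$ be the monodromy on $H_n(W_f)$. By Milnor and Orlik \cite{MO},
\begin{equation}\label{eq_MO}
 (-1)^{n+1}\tr h^m=\prod_{j\in I_m}(1-1/q_j)\qquad(m\geq1).
\end{equation}

Call an exponent \emph{isolated} if it is coprime to all the others. If $\Sigma(a)$ is a homotopy sphere, then $a$ has an isolated exponent. In addition, it has either a second isolated exponent or at least three exponents whose pairwise greatest common divisors are $2$ \cite[Satz~1]{Brieskorn}.

\subsection{Symplectic homology}

A \emph{mixed complex} is a dg module $C$ over $H_*(S^1)$. Its equivariant homology $H^{S^1}_*(C)$ has an operator $u$ of degree $-2$, which is related to $H_*(C)$ by the Gysin sequence. Duals and changes of coefficients are always derived.

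Let $W$ be a Liouville filling of $\Sigma_f$ with $c_1(W)=0$. The symplectic chain complex $SC(W)$ and its positive part $SC^+(W)$ are mixed complexes over $\ZZ$, graded by the Conley--Zehnder index. Up to quasi-isomorphism, they do not depend on the contact form \cite{BO,Gan_cyclic}. We use two known facts, both with arbitrary coefficients.

\begin{enumerate}[(S1)]
 \item The subquotient of $SC^+(W)$ belonging to the period $T$ has homology $H_{*-s_T}(\mcN_T)$ and equivariant homology $H^{S^1}_{*-s_T}(\mcN_T)$, where $S^1=\RR/T\ZZ$. No local systems occur, since the linearized flow is complex linear \cite[Section~5]{KvK}. In particular, the degrees of $SH(W)$ and $SH^+(W)$ are bounded above if $\rho\leq0$, and bounded below if $\rho\geq0$.
 \item If $f$ is terminal, then $SH^{+,S^1}_*(W)$, with its operator $u$, is the same for all such fillings $W$.
\end{enumerate}

For (S2), recall from McLean \cite{McLean} that $f$ is terminal exactly if its link is index-positive, which means that one can arrange $\mu_{\mathrm{CZ}}>3-n$. Stretching the neck then confines all curves defining the mixed complex $SC^+$ to the symplectization, see \cite[Section~4.1]{BO} and \cite[Section~4]{Zhou}. By \eqref{eq_shift}, this applies in case (i) of Theorem~\ref{thm_main}.

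\section{Torsion at large primes}\label{sec_torsion}

In this section, complexes are defined over a ring $R$ obtained from $\ZZ$ by inverting finitely many primes. The letter $p$ denotes one of the other primes, and $\KK$ is $\ZZ_{(p)}$ or $\FF_p$.

If a mixed complex $D$ has finitely generated total homology, then $u$ is an isomorphism in large degrees. We write $\hat H_i(D)$, $i\in\ZZ/2$, for the common value of $H_k^{S^1}(D)$ for large $k\equiv i$. This is the Tate homology of $D$. It has long exact sequences, and powers of $u$ give natural maps $\hat H_k(D)\to H^{S^1}_k(D)$.

\begin{defn}\label{def_slope}
A filtration $C=G^0\supset G^1\supset\cdots$ by mixed subcomplexes has \emph{slope} $\lambda>0$ if each $\gr^L=G^L/G^{L+1}$ has finitely generated total homology and, for some constant $c$,
\begin{enumerate}[(a)]
 \item $H_k(G^L)=0$ for $k\leq\lambda L-c$, and $H_k(C/G^L)=0$ for $k\geq\lambda L+c$;
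 \item $\hat H_*(\gr^L;\ZZ_{(p)})=0$ whenever $p\nmid L$.
\end{enumerate}
\end{defn}

After increasing $c$, both conditions hold with coefficients in $\KK$.

The next construction does not involve a filtration. Let $H_k=H_k^{S^1}(C;\KK)$, and fix $x>3\epsilon>0$ and $i\in\ZZ/2$. Let $k_1,\ldots,k_4$ be the largest integers of parity $i$ below
\[
 p(x-2\epsilon),\quad p(x-\epsilon),\quad p(x+\epsilon),\quad p(x+2\epsilon).
\]
Powers of $u$ define a map
\[
 \Phi_i\colon\im(H_{k_4}\to H_{k_3})\longrightarrow\im(H_{k_2}\to H_{k_1}),
\]
and we set
\[
 \ell_i(x;\KK)=\len\ker\Phi_i+\len\coker\Phi_{i+1}.
\]
Given $x$, $\epsilon$ and $p$, this depends only on the graded $\KK[u]$-module $H_*$. If the degrees of $H_*(C)$ are bounded above, it vanishes for large $p$.

\begin{lem}\label{lem_key}
Let $C$ have a filtration of slope $\lambda$, and fix $x>0$. For every sufficiently small $\epsilon$, and then all sufficiently large $p$,
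\[
 \ell_i(x;\KK)=\begin{cases}
 \len\hat H_i(\gr^{pm};\KK)&\text{if }x=\lambda m,\ m\in\ZZ,\\
 0&\text{if }x\notin\lambda\ZZ.
 \end{cases}
\]
\end{lem}

\begin{proof}
Choose $\epsilon$ such that $[x-3\epsilon,x+3\epsilon]$ meets $\lambda\ZZ$ at most in $x$. Let $(k,k')$ be $(k_1,k_2)$ or $(k_3,k_4)$. There is an integer $j\geq0$ with
\[
 \lambda pj<k<k'<\lambda p(j+1),
\]
and all three gaps grow linearly in $p$. So for large $p$, we can pick an integer $L$ with $k+c\leq\lambda L\leq k'-c$. Consider the projections
\[
 D''=C/G^{p(j+1)}\ \longrightarrow\ D'=C/G^L\ \longrightarrow\ D=C/G^{pj+1}.
\]
By (b), they are isomorphisms on $\hat H$. By (a),
\[
 H_{k'}=H_{k'}^{S^1}(D''),\quad H^{S^1}_{k'}(D')=\hat H_i(D'),\quad
 H_k=H_k^{S^1}(D'),\quad H_k^{S^1}(D)=\hat H_i(D).
\]
Hence we get a sequence
\[
 \hat H_i(D'')\longrightarrow H_{k'}\longrightarrow\hat H_i(D')\longrightarrow H_k\longrightarrow\hat H_i(D),
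\]
in which the map $H_{k'}\to H_k$ is the power of $u$. The first two arrows compose to an isomorphism, and so do the last two. It follows that the projection to $D$ identifies $\im(H_{k'}\to H_k)$ with $\hat H_i(D)$.

If $x\notin\lambda\ZZ$, both pairs $(k,k')$ give the same $j$, so $\Phi_i$ is an isomorphism. If $x=\lambda m$, then $\Phi_i$ is the projection
\[
 \hat H_i(C/G^{pm+1})\longrightarrow\hat H_i(C/G^{p(m-1)+1})\cong\hat H_i(C/G^{pm}),
\]
and the long exact sequence gives the claim.
\end{proof}

Whenever we compare two filtrations at some $x$, we take $\epsilon$ and $p$ suitable for both.

\section{Terminal singularities}\label{sec_terminal}

Let $\varphi$ be Euler's function, and define
\begin{equation}\label{eq_chi}
 \chi_m=\frac1m\sum_{e\mid m}\varphi(e)\tr h^{m/e}.
\end{equation}
The next three subsections prove the following.

\begin{prop}\label{prop_positive}
Let $\rho>0$. For a suitable $R$, the mixed complex $SC^+(W_f)\otimes R$ is quasi-isomorphic to one with a filtration of slope $2\rho$. For each $m\geq1$ and all large $p$,
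\[
 \len\hat H_1(\gr^{pm};\ZZ_{(p)})-\len\hat H_0(\gr^{pm};\ZZ_{(p)})=\chi_m.
\]
\end{prop}

\subsection{Vanishing cycles}

Morphism complexes are graded cohomologically, and Hochschild complexes $CC$ homologically. Let $V_1,\ldots,V_\mu\subset W_f$ be a distinguished basis of vanishing cycles, and let $\mcB$ be their Fukaya $A_\infty$-algebra. Choose $R$ such that all $HF^*(V_i,V_j;R)$ are free, and take $\mcB$ to be minimal and strictly unital. The directed subalgebra $\mcA$ is spanned by the units and the morphisms $V_i\to V_j$ with $i<j$. The quotient $\mcQ=\mcB/\mcA$ is an $\mcA$-bimodule.

Let $\mcW\supset\mcB$ be the full subcategory of the wrapped Fukaya category formed by the $V_i$ and the cocores of a Weinstein handle decomposition. Let $d$ be a common denominator of the weights, and put $\nu=2\rho d>0$. We rely on three results.

\begin{enumerate}[(F1)]
 \item Over $\ZZ$, the cocores generate the wrapped Fukaya category, and the diagonal bimodule of $\mcW$ is perfect \cite{GPS}. The open-closed map $CC(\mcW)\to SC(W_f)$ is a quasi-isomorphism over every field \cite{Gan_thesis,CDGG,GPS}, hence over $\ZZ$. It lifts to a morphism of mixed complexes, also over $\ZZ$ \cite{Gan_cyclic}.
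 \item Over $\CC$, the composition $\tau=T_{V_1}\cdots T_{V_\mu}$ of the twist functors satisfies $\tau^dK\cong K[-\nu]$ for every object $K$. This combines the Dehn twist triangle \cite[Section~17]{Seidel_book} with the fact that the $d$-th power of the monodromy is a boundary twist \cite[Section~4c]{Seidel_graded}. For the wrapped category, see \cite[Section~6]{LU}.
 \item Over $\CC$, the pair of algebras belonging to $f+x^2+y^2$ is quasi-isomorphic to $\mcA\subset\mcA\oplus\mcQ[-2]$, the trivial square-zero extension \cite[Proposition~4.4 and Theorem~6.4]{Seidel_susp}.
\end{enumerate}

Between Legendrians in general position, there are finitely many Reeb chords of length at most $d$. Each further turn of the flow lowers the cohomological degree by $\nu$. So the cohomology of any morphism complex in $\mcW$ is finitely generated in each degree, and it vanishes in large degrees.

We will twice use the following observation. Suppose that two twisted complexes over $\mcW$ or $\mcA$ become isomorphic over $\CC$. The isomorphisms form a Zariski open subset of a finite-dimensional vector space, so one of them is defined over $\QQ$. After inverting finitely many more primes, it is an isomorphism over $R$.

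\subsection{Duality}

The next lemma is an integral and equivariant form of the Koszul duality of Lekili and Ueda \cite[Section~6]{LU}, to whom the idea of using (F2) for this purpose is due. The pairing is the one used in \cite{BD}.

\begin{lem}\label{lem_duality}
For a suitable $R$, the mixed complexes $CC(\mcW)$ and $CC(\mcB^{\op})^\vee$ are quasi-isomorphic.
\end{lem}

\begin{proof}
In this proof, we replace $\mcW$ by a cofibrant dg model and $\mcB$ by the corresponding full subcategory. Write $yK=\hom(-,K)|_\mcB$. We first show that the cone $Z(K,K')$ of
\begin{equation}\label{eq_yoneda}
 \hom(K,K')\longrightarrow\operatorname{RHom}_\mcB(yK,yK')
\end{equation}
is acyclic. If $K$ is a twisted complex over $\mcB$, this is the Yoneda lemma.

Let $K$ be one of the finitely many cocores. We may assume that $\tau^dK\cong K[-\nu]$ over $R$. The natural map $K\to\tau^dK$ then gives a sequence
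\[
 K\longrightarrow K[-\nu]\longrightarrow K[-2\nu]\longrightarrow\cdots
\]
whose cones are twisted complexes over $\mcB$. So $Z(K,K')$ is the homotopy limit of the complexes $Z(K[-j\nu],K')$. In any fixed degree, the cohomologies of $\hom(K[-j\nu],K')$ and of $yK[-j\nu]$ vanish for large $j$. Hence the homotopy limit of the former and the homotopy colimit of the latter are acyclic. Both sides of \eqref{eq_yoneda} therefore vanish in the limit, and $Z(K,K')$ is acyclic.

Since the $V_i$ are compact, $P(V,K)=\hom(V,K)$ is a dg functor $\mcB^{\op}\otimes\mcW\to\Perf R$. The K\"unneth map and Morita invariance \cite{Loday,Keller} give a pairing of mixed complexes
\begin{equation}\label{eq_pairing}
 CC(\mcB^{\op})\otimes CC(\mcW)\longrightarrow CC(\Perf R)\simeq R.
\end{equation}
We have to show that its adjoint is a quasi-isomorphism, and for this we may forget the circle action.

For a semi-free $\mcB^{\op}$-bimodule $N$, let $M(N)$ be the $\mcW$-bimodule of $\mcB^{\op}$-bimodule maps $N\to\Hom_R(P,P)$. As in \eqref{eq_pairing}, the evaluation $N\otimes M(N)\to\Hom_R(P,P)$ gives a map
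\[
 \theta_N\colon CC(\mcW,M(N))\longrightarrow CC(\mcB^{\op},N)^\vee,
\]
which is natural in $N$. Suppose that $N$ is free on one generator at $(V,V')$. Then
\[
 M(N)\simeq\hom(V,-)^\vee\otimes\hom(V',-).
\]
By the Yoneda lemma, $CC(\mcW,M(N))\simeq\hom(V,V')^\vee$ and $CC(\mcB^{\op},N)\simeq\hom(V,V')$, both through chains of length zero. Elements $\xi$ and $b$ of these complexes pair to the supertrace of $c\mapsto\xi(c)b$, which is $\pm\xi(b)$. So $\theta_N$ is a quasi-isomorphism for such $N$.

The source and target of $\theta_N$ are exact in $N$ and turn direct sums into products. For the source, this holds because the diagonal of $\mcW$ is perfect. Hence $\theta_N$ is a quasi-isomorphism for every $N$. Now let $N$ be the bar resolution of the diagonal. The natural map $\mcW\to M(N)$ is then the quasi-isomorphism \eqref{eq_yoneda}, and it identifies $\theta_N$ with the adjoint of \eqref{eq_pairing}.
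\end{proof}

Reversing words identifies $CC(\mcB^{\op})$ with $CC(\mcB)$, up to the sign of the circle action. This sign affects nothing below.

\subsection{The weight filtration}

We return to the minimal model. Extend the units to a homogeneous basis of the morphism spaces of $\mcB$, and call the other basis elements \emph{letters}. A letter has \emph{weight} $0$ if it lies in $\mcA$, and weight $1$ otherwise. Let $F_L$ be the span of the words of total weight $\leq L$ in the normalized Hochschild complex $CC(\mcB)$. As $\mcA$ is a subalgebra, $F_L$ is a mixed subcomplex. The quotient $\gr_L=F_L/F_{L-1}$ is the weight $L$ part of the Hochschild complex of the trivial extension $\mcA\oplus\mcQ$, as in \cite{Goodwillie}. It has finite rank because $\mcA$ is directed.

\begin{lem}\label{lem_degrees}
For a suitable $R$, the homology of $\gr_L$ lies in degrees $-2\rho L+O(1)$.
\end{lem}

\begin{proof}
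All tensor products are over $\mcA$. For a $\mcB$-module $M$, the iterated twist $\tau M$ is the cone of $M\otimes\mcB\to M$; one sees this by writing out the reduced bar complex of $\mcA$. As a map of $\mcA$-modules, $M\otimes\mcB\to M$ is split by the inclusion $\mcA\subset\mcB$. Hence
\[
 \tau M\cong M\otimes\mcQ[1]\qquad\text{as $\mcA$-modules.}
\]

Apply this to $f+x^2+y^2$, for which $\rho$ increases by one; we may assume that $d$ is even. By (F3), the quotient bimodule becomes $\mcQ[-2]$, and the free module restricts to $Y=\mcA\oplus\mcQ[-2]$. So (F2) gives $Y\otimes\mcQ[-1]^{\otimes d}\cong Y[-\nu-2d]$, that is,
\[
 Y\otimes\mcQ[1]^{\otimes d}\cong Y[-\nu].
\]
Both sides are perfect $\mcA$-modules, so we may assume that this holds over $R$. Then the cohomology of $Y\otimes\mcQ[1]^{\otimes L}$ lies in degrees $2\rho L+O(1)$. The same follows for its summand $\mcQ[1]^{\otimes L}$. Since $\mcA$ is directed, only finitely many words in $\mcA$ occur in the complex
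\[
 E_L=CC(\mcA,\mcQ[1]^{\otimes L}),
\]
independently of $L$. So the homology of $E_L$ lies in degrees $-2\rho L+O(1)$.

Finally, let $L\geq1$. The words in $\gr_L$ whose leading entry has weight one form a subcomplex, which is $E_L$ shifted by one. The quotient is $CC(\mcA,\mcA\otimes\mcQ[1]^{\otimes L})\simeq E_L$. The lemma follows.
\end{proof}

The count in the next proof is of the kind used by Igusa \cite{Igusa} for Cartan determinants.

\begin{lem}\label{lem_necklaces}
If $p\nmid L$, then $\hat H_*(\gr_L;\ZZ_{(p)})=0$. If $p\nmid 2m$, then $\hat H_*(\gr_{pm};\ZZ_{(p)})$ is finite, and
\[
 \len\hat H_0(\gr_{pm};\ZZ_{(p)})-\len\hat H_1(\gr_{pm};\ZZ_{(p)})=\chi_m.
\]
\end{lem}

\begin{proof}
Filter $\gr_L$ by the number $k$ of letters. This is a finite filtration by mixed subcomplexes, so it suffices to prove both statements for the sum of its subquotients.

Give a letter $b$ the parity $\deg b-1$, and write $|w|$ for the total parity of a word $w$. Let $U_k$ be spanned by the cyclically composable words in $k$ letters, and let $\sigma$ be the rotation of $U_k$, with Koszul signs. The $k$-th subquotient consists of two copies of the weight $L$ part of $U_k$, one with and one without a leading unit. Its differential is $1-\sigma$, and its circle action is $1+\sigma+\cdots+\sigma^{k-1}$. So its equivariant homology is the homology of the group $\ZZ/k$ with coefficients in this part of $U_k$, shifted by one.

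This splits as a sum over the rotation classes of words. If $w$ has a stabilizer of order $r$, then $r\mid L$, and the class of $w$ contributes a shift of $H_*(\ZZ/r;\ZZ_{(p)})$. Here the generator acts on the coefficients by a sign, and we call $w$ \emph{good} if this sign is $+1$. The first statement follows.

Now let $L=pm$. A word contributes to $\hat H$ exactly if it is good and $p\mid r$. As $p$ is odd, these words are the powers $v^p$ of the good words $v$ of weight $m$. Each class contributes one copy of $\ZZ/p$, in parity $|v|$. So the difference of lengths is
\[
 c_m=\sum_v(-1)^{|v|},
\]
summed over the good rotation classes of weight $m$.

The good classes form a basis of the coinvariants of the spaces $U_k\otimes\QQ$. Let $X(t)$ be the matrix whose $(i,j)$-entry is the sum of $(-1)^{|b|}t^{\operatorname{weight}(b)}$ over the letters $b\colon V_i\to V_j$. A rotation of order $e$ has weighted supertrace $\tr X(t^e)^{k/e}$ on $U_k$. Averaging over all rotations gives
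\begin{equation}\label{eq_series}
 \sum_{m\geq1}c_mt^m=\sum_{k\geq1}\frac1k\sum_{e\mid k}\varphi(e)\tr X(t^e)^{k/e}
 =-\sum_{e\geq1}\frac{\varphi(e)}e\log\det(1-X(t^e)).
\end{equation}
Let $S$ be the unitriangular matrix of Euler characteristics of the morphism spaces of $\mcA$. Poincar\'e duality gives $1-X(t)=S+(-1)^ntS^T$. By the Picard--Lefschetz formula, $(-1)^{n+1}S^{-1}S^T$ has the same characteristic polynomial as $h$. Hence $\det(1-X(t))=\det(1-th)$, and expanding \eqref{eq_series} yields $c_m=\chi_m$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_positive}]
By (F1) and Lemma~\ref{lem_duality}, we may replace $SC(W_f)\otimes R$ by $CC(\mcB)^\vee$. For $L\geq1$, let $G^L=(CC(\mcB)/F_{L-1})^\vee$, so that $\gr^L=(\gr_L)^\vee$. The positive part is the cone of a map from the finite complex of constant orbits to $CC(\mcB)^\vee$. We take this cone as $G^0$.

Lemma~\ref{lem_degrees} gives condition (a) of Definition~\ref{def_slope}. Dualizing a complex with finite Tate homology exchanges the lengths of $\hat H_0$ and $\hat H_1$. So Lemma~\ref{lem_necklaces} gives condition (b) and the formula.
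\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm_wh}(a)]
As $\Sigma_f$ is index-positive, $SH^+(W_f)$ cannot detect a negative mean index; concretely, a terminal singularity is canonical, and so $\rho_f>0$ \cite{Reid}. Consider $\ell_1(x;\ZZ_{(p)})-\ell_0(x;\ZZ_{(p)})$ for the complex $SC^+(W_f)$. By Lemma~\ref{lem_key} and Proposition~\ref{prop_positive}, it equals $\chi_m$ at $x=2\rho_fm$ and vanishes elsewhere. By \eqref{eq_MO}, we have $\chi_1=(-1)^{n+1}\neq0$.

In particular, the degrees of $SH^+(W_f)$ are not bounded above. Since $W_f$ also fills $\Sigma_g$, (S1) forces $\rho_g>0$. So the same description holds for $W_g$, and by (S2) the two functions of $x$ coincide. Their first non-zero value shows that $\rho_f=\rho_g$. Then all $\chi_m$ agree. By \eqref{eq_chi} and induction, so do all $\tr h^m$, and these determine the characteristic polynomial.
\end{proof}

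For $v\geq2$, let $\pi_v$ be the product of the numbers $1-1/q_j$ over the weights with reduced denominator $v$. The right-hand side of \eqref{eq_MO} is $\prod_{v\mid m}\pi_v$. So in the situation above, $f$ and $g$ have the same $\pi_v$ for all $v$.

\begin{proof}[Proof of Theorem~\ref{thm_main}(i)]
If $v$ occurs $k$ times among the exponents, then $\pi_v=(1-v)^k$. This determines $k$ for $v\geq3$, and the remaining exponents equal $2$. (This last step is known from \cite{YS}.)
\end{proof}

\subsection{A generalization: compound Du Val singularities}

For general weights, we supplement $\rho$ and $\pi_v$ by some rational Betti numbers. Set $\kappa_T=0$ if $r_T=0$, and $\kappa_T=1$ if $r_T=-1$.

\begin{lem}\label{lem_poincare}
If $\rho>0$, the first page of the Morse--Bott spectral sequence for $SH^{+,S^1}_*(W;\QQ)$ has the Poincar\'e series
\[
 \frac{t^{n+1}}{1-t^2}+\sum_{L=1}^\infty\kappa_Lt^{\mu_\RS(L)}.
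\]
\end{lem}

\begin{proof}
By (S1), the contribution of any $T>0$ is
\[
 t^{\mu_\RS(T)}\Big(\frac{t^{r_T}-t^{-r_T}}{t-t^{-1}}+\kappa_T\Big),
\]
which is zero when $r_T\leq0$. The one-sided limits of $\mu_\RS$ at $T$ are $\mu_\RS(T)\pm r_T$, so the first summands telescope. It remains to note that $\mu_\RS(T)=n$ for small $T$, that $\mu_\RS(T)\to\infty$, and that $\kappa_T=0$ for $T\notin\ZZ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_wh}(b)]
The polynomials with given weights and an isolated singularity form a connected set. By Gray stability, their links are contactomorphic.

Conversely, let the links be contactomorphic. Then $g$ is terminal as well \cite{McLean}, so both singularities are cDV. They have multiplicity two, so each has a weight $q_0=\frac12$. A denominator $v\geq3$ occurs exactly if $|\pi_v|>1$, and the sign of $\pi_v$ gives the parity of the number of occurrences.

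Suppose first that no $v\geq3$ occurs three times, for either polynomial. Then each denominator occurs equally often for $f$ and $g$. If $v$ occurs once, $\pi_v$ determines the weight. At most one $v\geq3$ occurs twice, say for $q$ and $q'$. Then $\rho$ determines $q+q'$, and the identity $(\pi_v-1)qq'=1-q-q'$ determines $qq'$. So the weights agree.

Now suppose that the weights $q_1,q_2,q_3$ of $f$ all have the denominator $v\geq3$. Put $\theta_j=\frac12\log(1/q_j-1)>0$, so that $1-2q_j=\tanh\theta_j$. If $v$ occurred only once for $g$, comparing $\pi_v$ and $\rho$ would give
\[
 \tanh(\theta_1+\theta_2+\theta_3)=\tanh\theta_1+\tanh\theta_2+\tanh\theta_3,
\]
which is false. So $v$ occurs three times for $g$, and the following discussion applies to both polynomials.

Write $f=z_0^2+f'(z_1,z_2,z_3)$. As the singularity is cDV, $f'$ has a cubic term, so the largest of its weights, say $q_1$, is at least $\frac13$. As the singularity is isolated, $f'$ contains a monomial $z_1^ez_k$, and $\frac13\leq q_1<\frac12$ forces $e=2$. If $k=1$, then $v=3$ and all three weights are $\frac13$. So we may always assume $2q_1+q_2=1$. It follows that $v$ and $vq_2$ are odd, and that $2\rho=q_2+2q_3$. For odd $L$ not divisible by $v$, formula \eqref{eq_RS} becomes
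\begin{equation}\label{eq_cD}
 \mu_\RS(L)=2\rho L+3-2\sum_{j=1}^3\{Lq_j\}=2+2\floor{Lq_2/2}+2\floor{Lq_3},
\end{equation}
where $\{\cdot\}$ is the fractional part. This is even and non-decreasing in $L$. It is at most $2\rho v-1$ for $L<v$, and at least $2\rho v+1$ for $L>v$.

These $L$ have $\kappa_L=1$. Even $L$ not divisible by $v$ have $\kappa_L=0$, and multiples $L$ of $v$ have $\mu_\RS(L)=2\rho L\geq2\rho v$. By Lemma~\ref{lem_poincare}, the first page is even in degrees below $2\rho v$, so it equals the limit in degrees below $2\rho v-1$. For each $k<2\rho v-1$, the number of odd $L<v$ with $\mu_\RS(L)=k$ is therefore the same for $f$ and $g$. By monotonicity and the upper bound, $\mu_\RS(L)$ itself is the same for all odd $L<v$.

Let $w_j/v$ and $w_j'/v$, $j=1,2,3$, be the weights of $f$ and $g$. By \eqref{eq_cD},
\[
 \sum_j\{Lw_j/v\}=\sum_j\{Lw_j'/v\}
\]
for odd $L<v$. Replacing $L$ by $v-L$ gives this for all $0<L<v$. For residues coprime to $v$, the terminal lemma \cite[Theorem~5.4]{Reid} states that such an identity forces the six numbers $w_j,-w_j'$ to split into pairs with sum $0$ modulo $v$. Since $0<w_j,w_j'<v/2$, each pair has the form $w_j,-w_k'$ with $w_j=w_k'$.
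\end{proof}

\section{Brieskorn manifolds with $\sum 1/a_j<1$}\label{sec_negative}

\subsection{The periods}

In this range, symplectic homology may depend on the filling. We avoid the issue by studying two Reeb flows on the boundary of one filling.

\begin{prop}\label{prop_negative}
Let $\Sigma(a)$ and $\Sigma(b)$ be contactomorphic, with $\rho_a<0$. Then $\rho_b<0$. Moreover, $L\mapsto L\rho_a/\rho_b$ is a bijection between the periods of the two Reeb flows, and it preserves $r_L$ and $\kappa_L$.
\end{prop}

\begin{proof}
Let $W$ be the Milnor fiber of $a$, and let $C=SC(W)^\vee$. For $L\geq1$, let $G^L\subset C$ be the dual of the quotient complex belonging to the periods $\geq L$. By (S1) and \eqref{eq_RS}, condition (a) of Definition~\ref{def_slope} holds with $\lambda=2|\rho_a|$.

Up to regrading, $\hat H_*(\gr^L;\KK)$ is the equivariant cohomology of $\mcN_L$ in large degrees, for the action of $\RR/L\ZZ$. The orders of the stabilizers divide $L$. For $p\nmid L$, this equivariant cohomology is therefore $H^*(\mcN_L/S^1;\KK)$, which vanishes in large degrees. This is condition (b).

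Fix $m\geq1$, and let $p$ be large. Then $\mcN_{pm}=\mcN_m$. If this set is empty, $\gr^{pm}$ is acyclic. Otherwise, let $Y$ be the Borel construction for the action of $\RR/m\ZZ$ on $\mcN_m$, with Euler class $e\in H^2(Y)$. The module $H^*(Y;\KK)=H^*(\mcN_m/S^1;\KK)$ is free of rank $r_m+\kappa_m$, and $e$ acts nilpotently on it.

The Borel construction for $\RR/pm\ZZ$ is the circle bundle over $Y\times\CC P^\infty$ with Euler class $e-pu$. By its Gysin sequence, the total length of $\hat H_*(\gr^{pm};\KK)$ is the sum of the lengths of the kernel and cokernel of $e-p$ on $H^*(Y;\KK)$. Over $\ZZ_{(p)}$, this map has determinant $\pm p^{r_m+\kappa_m}$. Over $\FF_p$, it is $e$, and its kernel and cokernel make up $H^*(\mcN_m;\FF_p)$. So Lemma~\ref{lem_key} and \eqref{eq_betti} give
\[
 (\ell_0+\ell_1)(x;\ZZ_{(p)})=r_m+\kappa_m,\qquad(\ell_0+\ell_1)(x;\FF_p)=2+2\kappa_m
\]
if $x=2|\rho_a|m$ for a period $m$. At all other $x$, both numbers vanish.

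In particular, the degrees of $SH(W)$ are not bounded below. As $W$ fills $\Sigma(b)$, (S1) gives $\rho_b<0$. The Reeb flow of $b$ then computes the same numbers in the same way, and the proposition follows.
\end{proof}

\subsection{Recovering the exponents}

Keep the assumptions of Proposition~\ref{prop_negative}, and put $\alpha_j=|\rho_a|a_j$ and $\beta_j=|\rho_b|b_j$. For positive rationals, $\alpha\mid x$ means $x/\alpha\in\ZZ$, and least common multiples are understood accordingly. Write $\alpha_J=\lcm_{j\in J}\alpha_j$, and similarly $\beta_J$.

By the proposition, the numbers $\#\{j:\alpha_j\mid x\}$ and $\#\{j:\beta_j\mid x\}$ agree as soon as one of them is at least $2$. For each $k\geq2$, the multisets $\{\alpha_J\}_{|J|=k}$ and $\{\beta_J\}_{|J|=k}$ thus contain equally many divisors of every $x$. Removing smallest elements one at a time, we get
\begin{equation}\label{eq_multisets}
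 \{\alpha_J\}_{|J|=k}=\{\beta_J\}_{|J|=k}\qquad(k\geq2).
\end{equation}
For $k=n+1$, this says that $D=|\rho_a|\lcm(a)$ equals $|\rho_b|\lcm(b)$. By the case $k=n$, we can order $b$ such that $D_j=\lcm_{i\neq j}\alpha_i$ equals $\lcm_{i\neq j}\beta_i$ for all $j$. Put
\[
 e_j=\frac D{D_j}=\frac{a_j}{\gcd(a_j,\lcm_{i\neq j}a_i)}=\frac{b_j}{\gcd(b_j,\lcm_{i\neq j}b_i)}.
\]
If $e_j>1$, then $\alpha_J\nmid D_j$ exactly if $j\in J$, and likewise for $\beta_J$. So the case $k=2$ of \eqref{eq_multisets} gives
\begin{equation}\label{eq_pairs}
 \{\alpha_{ij}\}_{i\neq j}=\{\beta_{ij}\}_{i\neq j}\quad\text{if }e_j>1,
 \qquad\alpha_{ij}=\beta_{ij}\quad\text{if }e_i,e_j>1.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm_main}(ii)]
Here all $e_j>1$, so $\alpha_{ij}=\beta_{ij}$ for all $i\neq j$. The periodic manifolds belonging to this value are $\Sigma(a_i,a_j)$ and $\Sigma(b_i,b_j)$. Comparing $\kappa$ gives $\gcd(a_i,a_j)=\gcd(b_i,b_j)$. Multiplying the two identities, we get $\rho_aa_ia_j=\rho_bb_ib_j$. So $b_j/a_j$ does not depend on $j$, and the equality of the greatest common divisors shows that it is $1$.
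\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}(iii)]
Both tuples have an isolated exponent. We may assume that $a_0$ is isolated, so that $e_0=a_0$ and $\alpha_{0i}=e_0\alpha_i$. The definition of $\rho$ can be rewritten as
\begin{equation}\label{eq_rho}
 \frac1{|\rho_a|}-\sum_j\frac1{\alpha_j}=1=\frac1{|\rho_b|}-\sum_j\frac1{\beta_j}.
\end{equation}

Suppose that $b_0$ is isolated. Then $b_0=a_0$, and \eqref{eq_pairs} gives $\{\alpha_i\}_{i\geq1}=\{\beta_i\}_{i\geq1}$. Now \eqref{eq_rho} yields $\rho_a=\rho_b$, and we are done.

Otherwise, we may assume that $b_1=e_1$ is isolated. Write $a_1=e_1s$ and $b_0=e_0t$. By \eqref{eq_pairs}, we have $\alpha_{01}=\beta_{01}$, that is, $\rho_as=\rho_bt$. The remaining elements in \eqref{eq_pairs}, for $j=1$ and $j=0$, give
\[
 \Big\{\frac{s\,\alpha_i}{\gcd(s,a_i)}\Big\}_{i\geq2}=\{\beta_i\}_{i\geq2},\qquad
 \Big\{\frac{t\,\beta_i}{\gcd(t,b_i)}\Big\}_{i\geq2}=\{\alpha_i\}_{i\geq2}.
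\]
Taking products shows that $s\mid a_i$ and $t\mid b_i$ for $i\geq2$, and hence that $\{\alpha_i\}_{i\geq2}=\{\beta_i\}_{i\geq2}$. Multiplying \eqref{eq_rho} by $|\rho_a|s=|\rho_b|t$ now gives
\[
 (s-1)(1-1/e_0)=(t-1)(1-1/e_1).
\]
Since $s$ divides $a_1,\ldots,a_n$, Brieskorn's criterion implies $s\leq2$, and in the same way $t\leq2$. If $s=t=2$, then $e_0=e_1$, which is impossible because $a_0$ is coprime to $a_1$. Hence $s=t=1$. So $a_0=b_0$, $a_1=b_1$ and $\rho_a=\rho_b$, and the tuples agree up to order.
\end{proof}

\subsection{Finiteness and the remaining cases}\label{sec_further}

\begin{proof}[Proof of the last assertion of Theorem~\ref{thm_main}]
Suppose that there are infinitely many such tuples $b$. After reordering and passing to a subsequence, $b_0,\ldots,b_{k-1}$ are constant and $b_k,\ldots,b_n$ tend to infinity, for some $k\leq n$. Let $\sigma=\sum_{j<k}1/b_j$.

If $\sigma<1$, then $\rho_b\to\sigma-1<0$ and $|\rho_b|\lcm(b)\to\infty$. This contradicts \eqref{eq_multisets}. If $\sigma>1$, or if $\sigma=1$ and $k<n$, then all the tuples satisfy (i) and are rigid, again a contradiction.

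Finally, let $\sigma=1$ and $k=n$, and put $e=\lcm(b_0,\ldots,b_{n-1})$. The group $\prod_j\ZZ/b_j$ acts on the Milnor fiber $W_b$ by diagonal unitary maps. It preserves the contact form and the complex orientations used in (S1). So it acts on the spectral sequence for $SH^{+,S^1}_*(W_b;\QQ)$, by the natural action on the first page. The quotient of $\mcN_L/S^1$ by this group is a projective space. By \eqref{eq_shift}, the invariant part of the first page lies in degrees of one parity, so it survives.

Each multiple $L\leq b_n$ of $e$ is a period with $s_L=3-n$. Hence
\[
 \dim SH^{+,S^1}_{3-n}(W_b;\QQ)\geq\floor{b_n/e}\longrightarrow\infty.
\]
On the other hand, every $W_b$ fills the first manifold of the sequence. That manifold has $\rho>0$, so (S1) bounds this dimension independently of the filling. This is a contradiction.
\end{proof}

\begin{rmk}
Two kinds of tuples are not shown to be rigid. The first are the non-terminal tuples with $\rho\geq0$, for which (S2) is not available. By the subsequence argument above, for each $n$ all but finitely many of them lie in the finitely many one-parameter families with $\sum_{j<n}1/a_j=1$. For $n=3$, these families are $(2,3,6,k)$, $(2,4,4,k)$ and $(3,3,3,k)$.

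The second kind are the tuples with $\rho<0$ that satisfy neither (ii) nor (iii). Proposition~\ref{prop_negative} still applies to them, but it says little in the extreme case of a free circle action. There, rigidity would imply that the smooth quotients $\Sigma(a)/S^1$, which are of general type, are pairwise non-symplectomorphic.
\end{rmk}

\end{document}
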